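# Finite residuals of mapping class groups of simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the topological mapping class group of every compact simply connected manifold of dimension $d\ge5$ is residually finite, and that it is commensurable with an arithmetic group if the manifold is closed. This was known for smoothable 2-connected manifolds. The same conclusions hold for smooth mapping class groups when $d\not\equiv2\pmod 4$. In the remaining dimensions the finite residual consists of $bP$-spheres, and for closed manifolds we express it through the signature cocycle. Finally, for every non-trivial finite group $\pi$ we construct closed manifolds with fundamental group $\pi$ whose topological mapping class groups have infinite finite residual.

## 1. Introduction

The *finite residual* $\operatorname{fr}(G)$ of a group $G$ is the intersection of its finite-index subgroups, and $G$ is *residually finite* if $\operatorname{fr}(G)=1$. We call a homomorphism an *isogeny* if it has finite kernel and its image has finite index. Two groups are *commensurable* if they have isomorphic finite-index subgroups. They are *commensurable up to finite kernel* if they are connected by a zigzag of isogenies.

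A subscript $\partial$ indicates automorphisms fixing the boundary, which may be empty. If $M$ is smooth, connected and oriented, of dimension $d\ge5$, extension by the identity gives a homomorphism
$$\Theta_{d+1}\cong\pi_0\mathrm{Diff}_\partial(D^d)\to\pi_0\mathrm{Diff}_\partial(M).$$
Let $bP(M)$ be the image of the subgroup $bP_{d+2}$ of homotopy spheres that bound parallelisable manifolds. It is finite cyclic, and it is trivial for odd $d$.

### Previous results

* Sullivan showed that the mapping class group of a closed simply connected manifold of dimension at least 5 is commensurable up to finite kernel with an arithmetic group [Su77, Theorem 13.3]. This holds both smoothly and topologically; see [Ku, Remark 1.2(ii)].
* Krannich and Randal-Williams [KRW] used a theorem of Deligne to show that smooth mapping class groups need not be residually finite. So "up to finite kernel" cannot always be removed.
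* Mezher [Mez] proved that $\pi_0\mathrm{Homeo}_\partial(M)$ is residually finite if $M$ is **smoothable and 2-connected**, with $d\ge6$ if $M$ is closed and $d\ge5$ otherwise. For closed such $M$ he deduced that this group is arithmetic, in the sense of being commensurable with an arithmetic group. He also showed that $\operatorname{fr}(\pi_0\mathrm{Diff}(M))$ then lies in the image of $\Theta_{d+1}$.
* Krannich, Kupers and Mezher [KKM, Theorem 2.3] treated $W_g=\#^g(S^n\times S^n)$ for odd $n\ge3$. The finite residual of $\pi_0\mathrm{Diff}^+(W_g)$ is $bP(W_g)\cong bP_{2n+2}$ if $g\ge2$, and it is trivial if $g<2$.

### New results

**Theorem A.** *Let $M$ be a compact simply connected topological manifold of dimension $d\ge5$, with arbitrary boundary. Then $\pi_0\mathrm{Homeo}_\partial(M)$ is residually finite. If $M$ is closed, this group is commensurable with an arithmetic group.*

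The last part of the next theorem needs some notation. Let $M$ be closed, smooth and simply connected with $d\equiv2\pmod4$. Let $\Sigma\in bP(M)$ be the class of the Milnor sphere, which is a generator, and let $b$ be its order. For $\phi,\phi'\in\pi_0\mathrm{Homeo}^+(M)$ let $\tau_M(\phi,\phi')$ be the signature of the $M$-bundle over a pair of pants with monodromies $\phi,\phi'$. This is a 2-cocycle. Its reduction modulo $8b$ defines a central extension
$$0\to\mathbb Z/8b\to E(M)\to\pi_0\mathrm{Homeo}^+(M)\to1 .$$

**Theorem B.** *Let $M$ be a compact simply connected smooth manifold of dimension $d\ge5$, with arbitrary boundary.*

1. *$\operatorname{fr}(\pi_0\mathrm{Diff}_\partial(M))\subseteq bP(M)$.*
2. *If $d\not\equiv2\pmod4$, then $\pi_0\mathrm{Diff}_\partial(M)$ is residually finite. If $M$ is also closed, this group is commensurable with an arithmetic group.*
3. *If $d\equiv2\pmod4$ and $M$ is closed, then $\operatorname{fr}(E(M))\subseteq8\mathbb Z/8b$ and*
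$$\operatorname{fr}(\pi_0\mathrm{Diff}(M))=\{\Sigma^a: 8a\in\operatorname{fr}(E(M))\}.$$
*In particular, $\pi_0\mathrm{Diff}(M)$ is residually finite if it acts on $H_{d/2}(M;\mathbb Q)$ through a virtually free group. This is the case when $\dim H_{d/2}(M;\mathbb Q)\le2$.*

By [KKM], the conclusion of (2) fails in every dimension $d\ge6$ with $d\equiv2\pmod 4$, and the bound in (1) is attained. The next theorem shows that simple connectivity in Theorem A cannot be relaxed to allow any non-trivial finite fundamental group.

**Theorem C.** *Let $\pi$ be a non-trivial finite group, and let $d\ge10$ with $d\equiv2\pmod8$. There is a closed oriented smooth $d$-manifold $M$ with $\pi_1M\cong\pi$ such that the finite residuals of $\pi_0\mathrm{Homeo}(M)$ and $\pi_0\mathrm{Diff}(M)$ contain elements of infinite order. In particular, neither group is commensurable up to finite kernel with an arithmetic group.*

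An example is $(\mathbb{RP}^3\times S^7)\,\#\,\#^g(S^5\times S^5)$ for large $g$. By contrast, the group of homotopy classes of self-equivalences of a finite complex with finite fundamental group is commensurable up to finite kernel with an arithmetic group, by work of Triantafillou and of Bustamante, Krannich and Kupers [BKK].

### Method

We do not use embedding calculus. Instead we approximate the stable normal bundle of $M$ by a tower of normal structures whose fibres have finite homotopy groups. An element of the finite residual preserves all these structures and has null-bordant mapping torus for each of them. A compactness argument then produces a normal bordism to the identity, so only a surgery obstruction remains.

Several ideas come from elsewhere. The approximation and the compactness argument adapt those of Artin–Mazur [AM] and Sullivan [Su74], which also underlie [Mez]. Bordism invariants of mapping tori are classical [Kr], and their combination with finite structures is in the spirit of [RSP]. The Kervaire obstruction is handled with Brown's quadratic functions [Br]. The use of Deligne's theorem in Theorem C follows the idea of [KRW].

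## 2. Preliminaries

Part (a) of the following lemma also appears in the appendix of [GRW].

**Lemma 2.1.** *(a) A homomorphism $f\colon G\to H$ maps $\operatorname{fr}(G)$ into $\operatorname{fr}(H)$. If $f$ is an isogeny, it maps $\operatorname{fr}(G)$ onto $\operatorname{fr}(H)$.*

*(b) If $G$ and $H$ are commensurable up to finite kernel, then $G/\operatorname{fr}(G)$ and $H/\operatorname{fr}(H)$ are commensurable, and $\operatorname{fr}(G)$ is finite if and only if $\operatorname{fr}(H)$ is.*

*Proof.* The first claim is clear. Let $f$ be an isogeny and $h\in\operatorname{fr}(H)$. For each finite-index subgroup $U\le G$, the group $f(U)$ has finite index, so $U\cap f^{-1}(h)$ is non-empty. These subsets of the finite set $f^{-1}(h)$ are closed under finite intersections, so they have a common element. This proves (a).

By (a), an isogeny induces an isogeny $G/\operatorname{fr}(G)\to H/\operatorname{fr}(H)$. Its source is residually finite, so it is injective on a finite-index subgroup. Part (b) follows. ∎

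### Thin towers

Call a tower $A_1\leftarrow A_2\leftarrow\cdots$ of finitely generated abelian groups *thin* if, for all $j,r\ge1$, the image of $A_k\to A_j$ lies in $rA_j$ for all large $k$. A thin tower has $\lim A_j=0$, since $\bigcap_r rA_j=0$.

It suffices to check the condition for prime $r$. So a tower is thin exactly when $\operatorname{colim}_j\operatorname{Hom}(A_j,\mathbb F_p)=0$ for all primes $p$.

By compactness, thinness is also equivalent to $\lim_j(A_j\otimes\widehat{\mathbb Z})=0$. This limit is an exact functor of the tower. Hence subtowers, quotients and extensions of thin towers are thin.

### Results from manifold theory

In (P) and (S), $M$ is a compact simply connected manifold of dimension $d\ge5$, smooth or topological.

**(P)** Automorphisms of $M$ that are pseudoisotopic relative to $\partial M$ are isotopic relative to $\partial M$. See [Ce] for the smooth case, and [BLR] with Pedersen's appendix for the topological case.

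**(S)** Let $W\to M\times I^2$ be a degree one normal map. Suppose it is the identity over all boundary faces except $M\times I\times\{1\}$, over which it is a homotopy equivalence $C\to M\times I$. Let $\sigma\in L_{d+2}(\mathbb Z)$ be its surgery obstruction, and let $\Sigma_\sigma\in bP_{d+2}$ be the boundary of the plumbing with obstruction $\sigma$. Then $C\cong(M\times I)\#\Sigma_\sigma$ relative to the boundary.

Indeed, after a boundary connected sum with the negative of the plumbing, $W$ can be surgered to an $h$-cobordism [Wa99, KS]. In the topological category $\Sigma_\sigma$ is the standard sphere.

**(M)** Let $n$ be odd and $N$ a closed oriented $2n$-manifold. The signature of an oriented $N$-bundle over a pair of pants is $\tau(A,A')$, where $A,A'$ are the monodromies on the symplectic vector space $H_n(N;\mathbb R)$ and $\tau$ is Meyer's cocycle [Mey]. This cocycle is additive under orthogonal sums and vanishes if either argument is the identity.

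## 3. Finite approximations of the normal bundle

In §§3–7, $M$ is a compact simply connected oriented manifold of dimension $d\ge5$. Let $B=BSO$ in the smooth case and $B=BSTop$ in the topological case, and let $\nu\colon M\to B$ classify the stable normal bundle. The space $B$ is simply connected, its homotopy groups are finitely generated, and $\pi_2B=\mathbb Z/2$ [KS].

**Proposition 3.1.** *There is a factorisation*
$$M\xrightarrow{\ \simeq\ }X_\infty\to\cdots\to X_2\to X_1\to X_0=B$$
*of $\nu$, in which all maps $X_k\to X_j$ are fibrations, with the following properties.*

*(a) For $1\le j<\infty$, the space $X_j$ is simply connected, and the fibre of $X_j\to X_{j-1}$ has finite homotopy groups.*

*(b) $\operatorname{colim}_jH^*(X_j,M;\mathbb F_p)=0$ for every prime $p$.*

*(c) For $j\ge1$ the fibre $F_j$ of $X_\infty\to X_j$ is simply connected, and the tower $\{\pi_iF_j\}_j$ is thin for every $i\geq 2$.*

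*Proof.* If $\pi_2M\to\pi_2B$ is onto, put $X_1=B$. Otherwise $\nu$ lifts to the 2-connected cover of $B$, which we take as $X_1$. In both cases $M\to X_1$ is 2-connected.

Suppose we have a 2-connected map $M\to X_j$, with homotopy fibre $F_j$. Consider the tautological map
$$(X_j,M)\to(Q_j,*),\qquad Q_j=\prod_{p\le j}\ \prod_{i=3}^{j+2}K\big(H_i(X_j,M;\mathbb F_p),\,i\big).$$
Let $X_{j+1}$ be the homotopy fibre of $X_j\to Q_j$. The null-homotopy on $M$ lifts $M$ to $X_{j+1}$. Property (a) is clear.

For $p\le j$ and $i\le j+2$, every class in $H^i(X_j,M;\mathbb F_p)$ comes from $(Q_j,*)$, so it vanishes on $(X_{j+1},M)$. This gives (b).

There is a fibre sequence $F_{j+1}\to F_j\to\Omega Q_j$. By the Hurewicz theorem, the second map induces on $\pi_2$ the surjection
$$H_3(X_j,M)\to\prod_{p\le j}H_3(X_j,M)/p .$$
So $F_{j+1}$ is simply connected, and the induction continues. Define $X_\infty$ by factoring $M\to\lim X_j$ as a trivial cofibration followed by a fibration.

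It remains to prove thinness. All spaces below have finitely generated homotopy groups. Call a tower of connected spaces *acyclic* if the colimit of its reduced $\mathbb F_p$-cohomology vanishes for every $p$. We use the following fact.

$(*)$ Let $U_j\to V_j\to Y_j$ be a tower of fibre sequences with connected fibres and simply connected bases. Then $\{U_j\}$ is acyclic if and only if $\operatorname{colim}H^*(Y_j;\mathbb F_p)\to\operatorname{colim}H^*(V_j;\mathbb F_p)$ is an isomorphism for all $p$.

To see this, take the colimit of the Serre spectral sequences, which has
$$E_2=\operatorname{colim}H^*(Y_j)\otimes\operatorname{colim}H^*(U_j).$$
One direction is immediate. For the other, take a non-zero class of least positive degree on the fibre. It either survives, contradicting surjectivity, or transgresses non-trivially, contradicting injectivity.

Next, if $\{A_j\}$ is thin, then $\{K(A_j,n)\}$ is acyclic for all $n\ge1$. Indeed, given $j$ and $p$, choose $r$ such that $L=rA_j$ is torsion-free. For large $k$ the map $A_k\to A_j$ has image in $pL$, so it factors through $p\colon L\to L$. The latter induces zero on the reduced $\mathbb F_p$-cohomology of the torus $K(L,1)$. This proves the case $n=1$, and $(*)$ applied to path fibrations gives the rest.

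Let $F_j\langle i\rangle$ be the $(i-1)$-connected cover of $F_j$. By (b) and $(*)$, the tower $\{F_j\langle2\rangle\}=\{F_j\}$ is acyclic. If $\{F_j\langle i\rangle\}$ is acyclic, then
$$\operatorname{colim}\operatorname{Hom}(\pi_iF_j,\mathbb F_p)=\operatorname{colim}H^i(F_j\langle i\rangle;\mathbb F_p)=0,$$
so $\{\pi_iF_j\}$ is thin. Applying $(*)$ to $K(\pi_iF_j,i-1)\to F_j\langle i+1\rangle\to F_j\langle i\rangle$ shows that $\{F_j\langle i+1\rangle\}$ is acyclic. Induction on $i$ finishes the proof. ∎

An *$X_j$-manifold* is a manifold with a lift of its stable normal bundle to $X_j$. The maps $\ell_j\colon M\to X_j$ make $M$ an $X_j$-manifold. The bordism groups of $X_j$-manifolds are $\Omega_n(X_j)\cong\pi_n\mathrm{Th}(X_j)$, where $\mathrm{Th}(X_j)$ is the Thom spectrum; we need this only for $n\ge6$. They are finitely generated, and $\Omega_n(X_j)\otimes\mathbb Q\cong H_n(X_j;\mathbb Q)$. In particular:

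* $\Omega_n(X_\infty)$ is finite for $n>d$.
* $\Omega_n(X_j)$ is finite for $n$ odd and $j<\infty$, because $X_j\to B$ is a rational equivalence.

**Corollary 3.2.** *Let $K$ be $S^0$ or $K(\mathbb Z/2,m)$. Fix $n$, and put $A_j=\pi_n(\mathrm{Th}(X_j)\wedge K)$ for $1\le j\le\infty$.*

*(a) If $A_\infty$ is finite, then $A_\infty\to A_j$ is injective for all large $j$.*

*(b) Given $j,r\ge1$, for all large $k$ we have $\operatorname{im}(A_k\to A_j)\subseteq\operatorname{im}(A_\infty\to A_j)+rA_j$.*

*Proof.* By Proposition 3.1(b) and universal coefficients, the towers $\{H_s(X_j,M;\mathbb Z)\}$ are thin. Hence so are the corresponding towers with any finitely generated coefficients.

The Atiyah–Hirzebruch spectral sequence with $E^2$-term $H_s(X_j,M;\pi_t(\Sigma^\infty K))$ now shows that the relative homotopy groups of $\mathrm{Th}(X_\infty)\wedge K\to\mathrm{Th}(X_j)\wedge K$ form thin towers. So the kernels and the cokernels of $A_\infty\to A_j$ form thin towers. These two facts give (a) and (b) respectively. ∎

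## 4. Lifting the finite residual

Let $\mathcal M_0$ be $B\mathrm{Diff}^+_\partial(M)$ or $B\mathrm{Homeo}^+_\partial(M)$. The vertical stable normal bundle of the universal $M$-bundle gives each fibre a map to $B$.

For $j\le\infty$, let $\mathcal M_j$ be the space of points of $\mathcal M_0$ together with an $X_j$-structure on the corresponding fibre that equals $\ell_j$ on $\partial M$. Put
$$\Gamma_j=\pi_1\big(\mathcal M_j,(M,\ell_j)\big).$$
Thus $\Gamma_0$ is the orientation-preserving mapping class group. It has the same finite residual as the full mapping class group.

For $j\le k\le\infty$, the homotopy fibre of $\mathcal M_k\to\mathcal M_j$ is the space $\Phi_{k,j}$ of lifts of $\ell_j$ to $X_k$ that equal $\ell_k$ on $\partial M$. Its base point is $\ell_k$.

The pair $(M,\partial M)$ is homotopy equivalent to a finite CW pair [KS]. So for $k<\infty$, Proposition 3.1(a) and obstruction theory show that $\pi_0\Phi_{k,j}$ and $\pi_1\Phi_{k,j}$ are finite. Hence $\Gamma_k\to\Gamma_0$ is an isogeny, and Lemma 2.1 gives:
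$$\operatorname{fr}(\Gamma_k)\to\operatorname{fr}(\Gamma_0)\ \text{ is onto for all }k<\infty.\tag{4.1}$$

**Lemma 4.1.** *The set $\lim_k\pi_0\Phi_{\infty,k}$ consists of the base point alone.*

*Proof.* For $k\ge1$, $\Phi_{\infty,k}$ is the space of sections, fixed on $\partial M$, of a fibration over $M$ with simply connected fibre $F_k$. Replace $(M,\partial M)$ by a finite CW pair. Let $S^r_k$ be the pointed set of homotopy classes of such sections over the relative $r$-skeleton. We show by induction on $r$ that $\lim_kS_k^r$ is a point. For $r\le1$, each $S^r_k$ is a point.

For $r\ge2$, the cellular cochain group $C^r_k=C^r(M,\partial M;\pi_rF_k)$ acts on $S_k^r$ by modifying sections on the $r$-cells. This action is natural in $k$. The orbit $O_k$ of the base point is the preimage of the base point of $S_k^{r-1}$. By induction, $\lim_kS^r_k=\lim_kO_k$.

Now $O_k$ is the quotient of $C_k^r$ by the stabiliser of the base point. So $\{O_k\}$ is a quotient of the tower of abelian groups $\{C^r_k\}$, which is thin by Proposition 3.1(c). Hence $\lim_kO_k=0$. ∎

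**Proposition 4.2.** *For $j<\infty$, the group $\operatorname{fr}(\Gamma_j)$ lies in the image of $\Gamma_\infty\to\Gamma_j$.*

*Proof.* The group $\Gamma_j$ acts compatibly on the sets $\pi_0\Phi_{k,j}$ for $j\le k\le\infty$. The image of $\Gamma_\infty$ is the stabiliser of the base point $*\in\pi_0\Phi_{\infty,j}$. Let $\gamma\in\operatorname{fr}(\Gamma_j)$ and put $x=\gamma\cdot*$.

For $k<\infty$, the element $\gamma$ acts trivially on the finite set $\pi_0\Phi_{k,j}$. So $x$ maps to the base point of that set. Consider the fibre sequence
$$\Phi_{\infty,k}\to\Phi_{\infty,j}\to\Phi_{k,j}.$$
It shows that the preimage of $x$ in $\pi_0\Phi_{\infty,k}$ is non-empty. This preimage is an orbit of $\pi_1\Phi_{k,j}$, so it is finite.

An inverse sequence of non-empty finite sets has non-empty limit. Thus $x$ comes from $\lim_k\pi_0\Phi_{\infty,k}$, and $x=*$ by Lemma 4.1. ∎

## 5. Fillings, and the proofs of Theorems A and B(1)

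A loop representing $\gamma\in\Gamma_j$ classifies an $M$-bundle $C_\gamma\to I$. Its total space is an $X_j$-manifold, with an identification of $X_j$-manifolds $\partial C_\gamma=\partial(M\times I)$. Homotopic loops give isomorphic manifolds, with structures that are homotopic relative to the boundary. Concatenating loops corresponds to placing these manifolds end to end.

Let $T_\gamma$ be the closed $X_j$-manifold obtained from $\partial(M\times I^2)$ by replacing the face $M\times I\times\{1\}$ with $C_\gamma$. If $M$ is closed, $T_\gamma$ is the mapping torus. We call $M\times\{0\}\times I$ and $M\times\{1\}\times I$ its left and right faces.

Glue $T_\gamma\times[0,1]$ to $T_{\gamma'}\times[0,1]$ by identifying the right face of $T_\gamma\times\{1\}$ with the left face of $T_{\gamma'}\times\{1\}$. This gives an $X_j$-bordism $P_{\gamma,\gamma'}$ from $T_\gamma\sqcup T_{\gamma'}$ to $T_{\gamma\gamma'}$. Hence
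$$t_j\colon\Gamma_j\to\Omega_{d+1}(X_j),\qquad\gamma\mapsto[T_\gamma],$$
is a homomorphism, and it is natural in $j$.

An *$X_j$-filling* of $\gamma$ is a compact $X_j$-manifold $W$ with boundary $T_\gamma$. One exists exactly when $t_j(\gamma)=0$. Any two fillings of $\gamma$ differ, up to bordism relative to the boundary, by disjoint union with a closed $X_j$-manifold.

Given fillings $W,W'$ of $\gamma,\gamma'$, glue the right face of $W$ to the left face of $W'$. This gives a filling
$$W*W'\cong(W\sqcup W')\cup P_{\gamma,\gamma'}\tag{5.1}$$
of $\gamma\gamma'$.

Suppose now that $W$ is an $X_\infty$-filling of $\gamma\in\Gamma_\infty$. A retraction $X_\infty\to M$ turns its structure into a map $W\to M$ covered by a map of stable normal bundles. Extend the evident map $T_\gamma\to I^2$ over $W$. Together these give a degree one normal map $W\to M\times I^2$.

This map is the identity on all faces except $C_\gamma$. On $C_\gamma$ it is a homotopy equivalence, since it is the identity on one end of this bundle over $I$. Let $\sigma(W)\in L_{d+2}(\mathbb Z)$ be its surgery obstruction.

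**Lemma 5.1.** *Let $W$ be an $X_\infty$-filling of $\gamma\in\Gamma_\infty$, and let $\phi\in\Gamma_0$ be the image of $\gamma$. In the topological case, $\phi=1$. In the smooth case, $\phi$ is the image of $\Sigma_{\sigma(W)}$ in $bP(M)$, up to a universal sign.*

*Proof.* As a manifold with parametrised boundary, $C_\gamma$ is $M\times I$ with one end reparametrised by $\phi$. Two such manifolds are isomorphic relative to the boundary exactly when the corresponding automorphisms are pseudoisotopic. The manifold $(M\times I)\#\Sigma_\sigma$ is the one associated with the image of $\Sigma_\sigma$ in the mapping class group. Now apply (S) and (P). ∎

**Proposition 5.2.** *For all large $k<\infty$, every element of $\operatorname{fr}(\Gamma_k)$ is the image of an element $\gamma\in\Gamma_\infty$ that has an $X_\infty$-filling.*

*Proof.* By Corollary 3.2(a), $\Omega_{d+1}(X_\infty)\to\Omega_{d+1}(X_k)$ is injective for large $k$. Let $\gamma_k\in\operatorname{fr}(\Gamma_k)$. Then $t_k(\gamma_k)=0$, because finitely generated abelian groups are residually finite. By Proposition 4.2, $\gamma_k$ lifts to some $\gamma\in\Gamma_\infty$. Injectivity gives $t_\infty(\gamma)=0$. ∎

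*Proof of Theorems A and B(1).* Combine (4.1), Proposition 5.2 and Lemma 5.1. In the topological case they give $\operatorname{fr}(\Gamma_0)=1$. In the smooth case they give $\operatorname{fr}(\Gamma_0)\subseteq bP(M)$.

Arithmetic groups are residually finite. So by Sullivan's theorem and Lemma 2.1(b), the mapping class group of a closed simply connected manifold of dimension at least 5 is commensurable with an arithmetic group whenever it is residually finite. ∎

Since $bP_{d+2}=0$ for odd $d$, this also proves Theorem B(2) in odd dimensions.

## 6. Dimensions divisible by four

Let $M$ be smooth with $d\equiv0\pmod4$, and write $d+2=2m$, so that $m$ is odd. We must show that the Kervaire obstruction can be removed. In this section (co)homology has $\mathbb F_2$-coefficients unless stated otherwise, and $K=K(\mathbb Z/2,m)$.

### Quadratic functions

We use the following facts from [Br, §1]. Let $W$ be a compact connected $2m$-manifold. The group of stable maps $\{W/\partial W,K\}$ fits into an exact sequence
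$$0\to\mathbb Z/2\to\{W/\partial W,K\}\to H^m(W,\partial W)\to0 .\tag{6.1}$$
The non-zero element $\lambda$ of the kernel is the collapse onto a top cell, followed by the generator of $\pi^s_{2m}(K)=\mathbb Z/2$. The stable classes $\{u\}$ of the elements $u\in H^m(W,\partial W)$ satisfy
$$\{u+v\}=\{u\}+\{v\}+\langle u\cup v,[W]\rangle\lambda .\tag{6.2}$$

Put
$$A_j=\pi_{2m}(\mathrm{Th}(X_j)\wedge K)=\Omega_{2m}(X_j\times K,\,X_j\times*).$$
By Atiyah duality, an $X_j$-structure on $W$ gives a homomorphism $\{W/\partial W,K\}\to A_j$. It sends $\{u\}$ to the relative bordism class $[W,u]$. It sends $\lambda$ to an element that is independent of $W$, which we also call $\lambda$.

For $W=M\times I^2$ and $j=\infty$, this homomorphism is an isomorphism. Cup products vanish on the suspension $(M\times I^2)/\partial$. So (6.1) and (6.2) show that $A_\infty$ is finite, and that it is the direct sum of $\langle\lambda\rangle\cong\mathbb Z/2$ and the subgroup of classes $[M\times I^2,u]$.

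Using Corollary 3.2(a) and Proposition 3.1(b), **fix $j<\infty$** such that both maps
$$A_\infty\to A_j\qquad\text{and}\qquad H_{m-1}(M)\to H_{m-1}(X_j)$$
are injective. Since $\mathbb Q/\mathbb Z$ is injective, there is a homomorphism $h\colon A_j\to\mathbb Q/\mathbb Z$ with $h(\lambda)=\frac12$ and $h[M\times I^2,u]=0$ for all $u$.

For any compact $X_j$-manifold $W^{2m}$, define $q\colon H_m(W)\to\mathbb Q/\mathbb Z$ by $q(x)=h[W,u]$, where $u$ is Poincaré dual to $x$. Then
$$q(x+y)=q(x)+q(y)+\tfrac12\,x\cdot y .$$
The function $q$ is natural for codimension zero embeddings of $X_j$-manifolds, and it vanishes for $M\times I^2$.

Consider the Gauss sum
$$S(W)=\sum_{x\in H_m(W)}e^{2\pi i\,q(x)}.$$
We use these standard facts about such sums; see [Br, Theorem 1.20].

* The sum is either zero or a positive multiple of an eighth root of unity.
* It is non-zero if the bilinear form is non-degenerate. If in addition $q$ takes values in $\frac12\mathbb Z/\mathbb Z$, the sum is real with sign $(-1)^{\mathrm{Arf}(q)}$.
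* If $q$ vanishes on a subspace $J$, the sum equals the sum over $J^\perp$. This is seen by summing over the cosets of $J$.

When $S(W)\ne0$, define $\beta(W)\in\mathbb Z/8$ by $S(W)=|S(W)|\,e^{2\pi i\beta(W)/8}$. This invariant is additive under disjoint union. It applies to $X_k$-manifolds for all $j\le k\le\infty$.

**Lemma 6.1.** *(a) On closed manifolds, $\beta$ defines a homomorphism $\Omega_{2m}(X_j)\to\mathbb Z/8$.*

*(b) The invariant $\beta(W)$ is defined for every $X_j$-filling $W$. It is invariant under bordism relative to the boundary, and $\beta(W*W')=\beta(W)+\beta(W')$.*

*(c) For an $X_\infty$-filling $W$ we have $\beta(W)=4\sigma(W)$, where $\sigma(W)\in L_{2m}(\mathbb Z)=\mathbb Z/2$.*

*Proof.* (a) The intersection form of a closed manifold is non-degenerate. If $W=\partial V$, then $q$ vanishes on the image of $H^m(V)$, which is its own orthogonal complement. So $S(W)>0$.

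(b) The inclusion of a side face into a filling is injective on $H_{m-1}$, by the choice of $j$. So the Mayer–Vietoris map
$$H_m(W)\oplus H_m(W')\to H_m(W*W')$$
is onto. The images of the two summands are orthogonal, and $q$ is preserved. Hence $S(W*W')$ is a positive multiple of $S(W)S(W')$.

Next let $U$ be a filling of the constant loop, and put $\widehat U=U\cup_\partial-(M\times I^2)$. Let $J\subseteq H_m(\widehat U)$ be the image of $H_m(M\times I^2)$. Then $q$ vanishes on $J$. By duality, the image of $H_m(U)$ in $H_m(\widehat U)$ is $J^\perp$. So $S(U)$ is a positive multiple of $S(\widehat U)$, which is non-zero.

Given a filling $W$ of $\gamma$, choose a filling $W'$ of $\gamma^{-1}$ and apply this to $U=W*W'$. We get $S(W)\neq0$ and $\beta(W)=\beta(\widehat U)-\beta(W')$. Bordism invariance now follows from (a).

(c) By (b) we may do surgery to make $W\to M\times I^2$ $m$-connected. The integral surgery kernel $\mathcal K\subseteq H_m(W;\mathbb Z)$ is then free and unimodular. It carries Wall's quadratic refinement $\mu\colon\mathcal K\to\mathbb Z/2$, whose Arf invariant is $\sigma(W)$. After a trivial surgery we may assume that $\mathcal K$ contains elements $e,f$ with $e\cdot f=1$ and $\mu(e)=\mu(f)=0$.

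We have $H_m(W)=\mathcal K/2\oplus H_m(M)$. The second summand comes from a collar of a side face. So it lies in the radical, and $q$ vanishes on it. It therefore suffices to show that $q=\frac12\mu$ on $\mathcal K$.

Suppose $\mu(x)=0$. Then $x$ is represented by an embedding $S^m\times D^m\subseteq W$ whose $X_\infty$-structure extends over $D^{m+1}\times D^m$ [Wa99, §§1, 5]. The class dual to the core is pulled back from $D^m/\partial D^m$, so it extends too. Thus $q(x)=0$.

So the homomorphism $q-\frac12\mu$ vanishes on $\mu^{-1}(0)$. This set generates $\mathcal K$. Indeed, it contains $e$ and $f$, and for each $x$ orthogonal to both it contains either $x$ or $x+e+f$. ∎

*Proof of Theorem B(2) for $d\equiv0\pmod4$.* By Corollary 3.2(b) with $r=8$, for large $k$ we have
$$\beta(\Omega_{2m}(X_k))=\beta(\Omega_{2m}(X_\infty))=:R\subseteq\mathbb Z/8 .$$
Fix such a $k$, large enough for Proposition 5.2 as well. The subgroup $\ker t_k\le\Gamma_k$ has finite index, since $d+1$ is odd. By Lemma 6.1(b), evaluating $\beta$ on an $X_k$-filling defines a homomorphism
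$$\chi\colon\ker t_k\to(\mathbb Z/8)/R .$$
Its target is finite, so it vanishes on $\operatorname{fr}(\ker t_k)=\operatorname{fr}(\Gamma_k)$.

Let $\phi\in\operatorname{fr}(\Gamma_0)$. Lift it to $\operatorname{fr}(\Gamma_k)$ by (4.1), and then to an element $\gamma\in\Gamma_\infty$ with an $X_\infty$-filling $W$ by Proposition 5.2. The vanishing of $\chi$ says that $\beta(W)\in R$. After adding a closed $X_\infty$-manifold to $W$, we may assume $\beta(W)=0$. Then $\sigma(W)=0$ by Lemma 6.1(c), and $\phi=1$ by Lemma 5.1. Commensurability with an arithmetic group follows as in §5. ∎

## 7. Dimensions congruent to two modulo four

*Proof of Theorem B(3).* The signature vanishes on the finite group $\Omega_{d+2}(X_\infty)$. So by Corollary 3.2(b), for large $k$ every closed $X_k$-manifold of dimension $d+2$ has signature divisible by $8b$. Fix such a $k$, large enough for Proposition 5.2 as well.

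Write $E(M)=\mathbb Z/8b\times\pi_0\mathrm{Homeo}^+(M)$, with product
$$(x,\phi)(x',\phi')=(x+x'+\tau_M(\phi,\phi'),\ \phi\phi').$$
Define
$$\chi\colon\ker t_k\to E(M),\qquad\gamma\mapsto(\operatorname{sign}W,\ \bar\gamma),$$
where $W$ is an $X_k$-filling of $\gamma$ and $\bar\gamma$ is the underlying topological mapping class. This is well defined by the choice of $k$.

Since $M$ is closed, $P_{\gamma,\gamma'}$ is the $M$-bundle over a pair of pants with monodromies $\bar\gamma,\bar\gamma'$. So (5.1) and Novikov additivity show that $\chi$ is a homomorphism.

The map $\ker t_k\to\Gamma_0$ is an isogeny. So is $\Gamma_0\to\pi_0\mathrm{Homeo}^+(M)$, by smoothing theory ([KS, Essay V]; see [Mez, §4.5]). Hence $\chi$ is an isogeny. By Lemma 2.1, $\operatorname{fr}(\Gamma_k)$ maps onto both $\operatorname{fr}(E(M))$ and $\operatorname{fr}(\Gamma_0)$.

Each element of $\operatorname{fr}(\Gamma_k)$ lifts to an element of $\Gamma_\infty$ with an $X_\infty$-filling $W$. The intersection form of $M\times I^2$ is zero, so $\operatorname{sign}W=8\sigma(W)$. By Lemma 5.1, the images of this element are
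$$(8\sigma(W),1)\in E(M)\qquad\text{and}\qquad\Sigma^{\pm\sigma(W)}\in\Gamma_0 .$$
This proves the formula.

Finally, suppose the action on $H_{d/2}(M;\mathbb Q)$ is through a virtually free group. By (M), on a finite-index subgroup the cocycle $\tau_M$ is pulled back from a free group. So $E(M)$ splits over that subgroup. It is then residually finite by Theorem A, and the formula gives $\operatorname{fr}(\Gamma_0)=1$. ∎

## 8. Finite fundamental groups

We prove Theorem C. Write $d=2n$, so that $n\ge5$ and $n\equiv1\pmod4$.

### The manifolds

Let $Y'$ be a compact oriented smooth $(2n-1)$-manifold, built from handles of index at most 3, with $\pi_1Y'=\pi$ and $\pi_2Y'=0$. For example, take a regular neighbourhood in $\mathbb R^{2n-1}$ of a finite 3-skeleton of $B\pi$. For $\pi=\mathbb Z/2$ one can take $\mathbb{RP}^3\times D^{2n-4}$.

Let $W_{g,1}$ be $\#^g(S^n\times S^n)$ with an open disc removed. Put
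$$Y=Y'\times I,\qquad V=Y\,\natural\,W_{g,1},\qquad M=V\cup_\partial Y,$$
where the boundary connected sum is taken along $Y'\times\{1\}$. Then $\pi_1M=\pi_1V=\pi$ and $\pi_2V=0$.

Tildes denote universal covers. We have
$$H:=H_n(\widetilde V;\mathbb Z)=H_n(\widetilde M;\mathbb Z)=\mathbb Z\pi\otimes\mathbb Z^{2g},$$
an orthogonal sum of $|\pi|$ copies of the standard symplectic lattice. Let $N=\sum_{a\in\pi}a$, and write
$$H\otimes\mathbb Q=(N\otimes\mathbb Q^{2g})\perp H' .$$
The transfer identifies the first summand with $H_n(M;\mathbb Q)=\mathbb Q^{2g}$, multiplying the form by $|\pi|$.

Each $f\in\mathrm{Diff}_\partial(V)$ has a unique lift $\tilde f$ fixing $\partial\widetilde V$, and this lift commutes with deck transformations. We extend $f$ and $\tilde f$ by the identity to $M$ and $\widetilde M$.

### A group of twists

Every $w\in2\mathbb Z^{2g}$ is represented by an embedded sphere in $W_{g,1}$ with trivial normal bundle. This follows from Wall's formula $\alpha(x+y)=\alpha(x)+\alpha(y)+(x\cdot y)[TS^n]$ for normal bundles [Wa62], since $2[TS^n]=0$ for odd $n$.

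Tube together $|\pi|$ parallel copies of this sphere, along arcs representing the elements of $\pi$. This gives an embedding $S^n\times D^n\subseteq V$ representing $N\cdot w\in\pi_nV$.

Let $\kappa\colon(D^n,\partial D^n)\to(SO(n+1),1)$ be a smooth clutching function for $TS^{n+1}$, constant near the boundary. Its composite with the evaluation map $SO(n+1)\to S^n$ has degree $\pm2$. Define $f_w\in\mathrm{Diff}_\partial(V)$ to be $(s,y)\mapsto(\kappa(y)s,y)$ on $S^n\times D^n$, and the identity elsewhere.

The sphere has $|\pi|$ lifts to $\widetilde V$, each representing $N\otimes w$. So, after inverting $f_w$ if necessary,
$$(\tilde f_w)_*(x)=x+2|\pi|\,\langle x,N\otimes w\rangle\,N\otimes w .$$
Thus $\tilde f_w$ acts trivially on $H'$. On $N\otimes\mathbb Q^{2g}$ it acts by the transvection
$$v\mapsto v+2|\pi|^2\langle v,w\rangle w .$$

These transvections generate a normal subgroup $\Lambda\le Sp_{2g}(\mathbb Z)$ that contains a non-trivial power of an elementary transvection. For $g\ge2$ such a subgroup has finite index [Men]. So finitely many of the transvections generate $\Lambda$.

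Let $G\le\pi_0\mathrm{Diff}_\partial(V)$ be generated by the corresponding $f_w$. Let $\rho\colon G\to\Lambda$ be the action on $H_n(M;\mathbb Q)$, and put $\Delta=\ker\rho$. Note that $\Delta$ acts trivially on $H$.

**Lemma 8.1.** *A finite-index subgroup of $\Delta$ is central in $G$.*

*Proof.* The manifold $V$ is obtained from $Y$ by attaching $2g$ handles of index $n$. Let $D=\bigsqcup D_i$ be the union of their cocores.

*Step 1: for $f\in\Delta$, the map $f|_D$ is homotopic to the inclusion relative to $\partial D$.*

Let $\delta_i=[f(D_i)\cup-D_i]\in\pi_nV$. Let $r\colon V\to Y$ be a retraction sending $W_{g,1}$ into a disc. By the relative Hurewicz theorem, $r_*$ and the Hurewicz map of $\widetilde V$ give an isomorphism $\pi_nV\cong\pi_nY\oplus H$.

The map $r$ is null-homotopic on the copy of $S^n\times D^n$ supporting $f_w$. So it is homotopic, relative to $\partial V$, to a map that is constant there. It follows that $rf_w\simeq r$ relative to $\partial V$. The same then holds for every element of $G$, so $r_*\delta_i=0$.

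The map $H\to H_n(\widetilde V,\partial\widetilde V)$ is onto, because $H$ is unimodular and $H_{n-1}(\widetilde V)=0$. Let $x\in H$ map to the class of a lift of $D_i$. The Hurewicz image of $\delta_i$ is then $\tilde f_*x-x=0$. Hence $\delta_i=0$.

*Step 2: this homotopy class contains only finitely many isotopy classes of embeddings.*

By Smale–Hirsch theory it contains finitely many regular homotopy classes, since $\pi_n(O(2n)/O(n))=\mathbb Z/2$ for odd $n$. The isotopy classes of embeddings regularly homotopic to a given embedding $u$ form a quotient of the set
$$\pi_1\big(\mathrm{Imm}_\partial(D,V),\mathrm{Emb}_\partial(D,V),u\big).$$

Dax's theorem ([Dax]; see [KT, §4.1]) applies in degrees at most $2\dim V-3\dim D-3=n-3$. It identifies this set with a normal bordism group $\Omega_1(\mathcal C_u;\theta_u)$. Here $\theta_u$ is a stable vector bundle, and $\mathcal C_u$ is doubly covered by the space of triples $(x,y,\omega)$, where $x\ne y$ in $D$ and $\omega$ is a path from $u(x)$ to $u(y)$.

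This double cover fibres over the space of ordered pairs of distinct points of $D$, with fibre $\Omega V$. Both base and fibre have finitely many components, all simply connected. So $\mathcal C_u$ has finitely many components, each with finite fundamental group. By the Atiyah–Hirzebruch spectral sequence, $\Omega_1(\mathcal C_u;\theta_u)$ is finite.

*Step 3: conclusion.*

The group $\pi_nO(n)$ is finite, as $n\equiv1\pmod4$. So an embedded disc has finitely many homotopy classes of normal framings relative to its boundary. Together with Steps 1 and 2, this shows that a finite-index subgroup of $\Delta$ fixes the isotopy class of the embedding of the handles.

By isotopy extension, the elements of this subgroup are represented by diffeomorphisms supported in $Y=Y'\times I$. These can be isotoped to have support in an arbitrarily thin collar of $Y'\times\{0\}\subseteq\partial V$. They are therefore central in $\pi_0\mathrm{Diff}_\partial(V)$. ∎

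### A signature defect

The following is a version of the Atiyah–Singer $\rho$-invariant; compare [Wa99, §14B]. Let $T$ be a closed oriented topological $(2n+1)$-manifold with a principal $\pi$-bundle.

Rationally, oriented topological bordism of $B\pi$ agrees with that of a point, and it vanishes in odd degrees. So some positive multiple $sT$ bounds a manifold $U$ with a principal $\pi$-bundle $\widetilde U$. Put
$$\delta(T)=\tfrac1s\big(\operatorname{sign}\widetilde U-|\pi|\operatorname{sign}U\big)\in\mathbb Q .$$
For closed $U$, the expression in brackets is a bordism invariant that vanishes for trivial bundles, so it vanishes always. Hence $\delta(T)$ is well defined, by Novikov additivity.

For $f\in G$, let $T_f$ be the mapping torus of $f\colon M\to M$, with the principal bundle given by the mapping torus of $\tilde f$. Since $\pi$ is non-trivial, we can define
$$\psi(f)=\frac{\delta(T_f)}{1-|\pi|}.$$

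Let $P$ be the $M$-bundle over a pair of pants with monodromies $f,f'\in G$, and let $\widetilde P$ be its $\pi$-cover with monodromies $\tilde f,\tilde f'$. Since $G$ acts trivially on $H'$, (M) gives
$$\operatorname{sign}\widetilde P=\operatorname{sign}P=\tau(\rho f,\rho f').$$
Novikov additivity now yields
$$\psi(ff')=\psi(f)+\psi(f')+\tau(\rho f,\rho f').\tag{8.1}$$
In particular, $\psi$ is a homomorphism on $\Delta$.

### Applying Deligne's theorem

Let $\widetilde{Sp}_{2g}(\mathbb Z)$ be the preimage of $Sp_{2g}(\mathbb Z)$ in the universal cover of $Sp_{2g}(\mathbb R)$. It is a central extension by $\mathbb Z$; let $\varepsilon\in H^2(Sp_{2g}(\mathbb Z);\mathbb Z)$ be its class. For all sufficiently large $g$, the following hold.

* The finite residual of $\widetilde{Sp}_{2g}(\mathbb Z)$ contains $2\mathbb Z$ [De].
* For every finite-index subgroup $\Lambda_1\le Sp_{2g}(\mathbb Z)$, the space $H^2(\Lambda_1;\mathbb Q)$ is one-dimensional and spanned by $\varepsilon$ [Bo].
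* The class $[\tau]$ is a non-zero multiple of $\varepsilon$ [Mey].

Fix such a $g$.

**Lemma 8.2.** *There is an element $x\in\operatorname{fr}(G)\cap\Delta$ with $\psi(x)\ne0$.*

*Proof.* Let $Z\le\Delta$ be a finite-index subgroup that is central in $G$. A finite-index subgroup of $G$ acts trivially on $\Delta/Z$ by conjugation. That subgroup is finitely generated, and it acts on $\Delta$ through $\operatorname{Hom}(\Delta/Z,Z)$, an abelian group of finite exponent. So the centraliser $G_1$ of $\Delta$ has finite index in $G$.

Put $\Delta_1=G_1\cap\Delta$ and $\Lambda_1=\rho(G_1)$. We obtain a central extension
$$0\to\Delta_1\to G_1\to\Lambda_1\to1,$$
with class $c\in H^2(\Lambda_1;\Delta_1)$. The abelian group $\Delta_1$ is finitely generated, because $G_1$ is finitely generated and $\Lambda_1$ is finitely presented. By (8.1), $\psi_*c=[\tau]\neq0$ in $H^2(\Lambda_1;\mathbb Q)$.

The homology groups of the arithmetic group $\Lambda_1$ are finitely generated, so
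$$H^2(\Lambda_1;\Delta_1)\otimes\mathbb Q=\mathbb Q\varepsilon\otimes\Delta_1 .$$
Hence $sc=z_*\varepsilon$ for some integer $s\ge1$ and some $z\in\Delta_1$, regarded as a homomorphism $\mathbb Z\to\Delta_1$. Applying $\psi_*$ shows that $\psi(z)\ne0$.

Let $G_2$ be the central extension of $\Lambda_1$ by $\Delta_1$ with class $sc$. There are two homomorphisms into it over $\Lambda_1$:

* an isogeny $G_1\to G_2$, which is multiplication by $s$ on $\Delta_1$;
* a homomorphism $\widetilde\Lambda_1\to G_2$ sending $1\in\mathbb Z$ to $z$, where $\widetilde\Lambda_1$ is the preimage of $\Lambda_1$ in $\widetilde{Sp}_{2g}(\mathbb Z)$.

The second homomorphism and Deligne's theorem give $2z\in\operatorname{fr}(G_2)$. By Lemma 2.1(a), $2z$ is the image of some $x\in\operatorname{fr}(G_1)=\operatorname{fr}(G)$. Then $x\in\Delta_1$ and $sx=2z$, so $\psi(x)\ne0$. ∎

*Proof of Theorem C.* The images of $x$ in $\pi_0\mathrm{Diff}(M)$ and $\pi_0\mathrm{Homeo}(M)$ lie in the finite residuals. Suppose that $x^k$ is topologically isotopic to the identity of $M$ for some $k\ge1$.

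Lifting the isotopy shows that $\tilde x^k$ is equivariantly isotopic to a deck transformation. So $\tilde x^{k|\pi|}$ is equivariantly isotopic to the identity. The mapping torus of $x^{k|\pi|}$, with its principal bundle, is therefore homeomorphic to $\partial(M\times D^2)$ with the cover $\partial(\widetilde M\times D^2)$. Hence
$$k|\pi|\,\psi(x)=\psi(x^{k|\pi|})=0,$$
which contradicts Lemma 8.2.

So both images of $x$ have infinite order. Arithmetic groups are residually finite, so the last assertion follows from Lemma 2.1(b). ∎
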